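# Finite volume flows and Novikov's exponential growth conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every analytic Morse 1-form and almost every analytic metric, we prove that the number of gradient lines of action at most $L$ between zeros of adjacent index grows at most exponentially in $L$. The same holds for the volume of the unstable manifolds and of the Harvey–Lawson graph of the flow. These bounds also hold for a $C^\infty$-dense set of smooth gradients, which proves a conjecture of Burghelea and Haller. The word "almost" cannot be removed: we construct an analytic transverse gradient with a Novikov incidence coefficient whose radius of convergence is zero.

## 1. Introduction

Let $M$ be a closed $n$-manifold, and let $X$ be a vector field with flow $\varphi_t$ and hyperbolic zeros. Put $\operatorname{ind}p=\dim W^u(p)$. A closed 1-form $\omega$ is a *Lyapunov form* if $\omega(X)<0$ away from the zeros of $X$. The main example is $X=-\operatorname{grad}\omega$ for a Morse form $\omega$. The *action* of an orbit segment $\gamma$ is $-\int_\gamma\omega$.

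We call $X$ *transverse* if $W^u(p)\pitchfork W^s(q)$ for all zeros $p,q$. A closed orbit is *nondegenerate* if no eigenvalue of its linearized return map is a root of unity.

When $\omega$ is not exact, a transverse gradient can have infinitely many orbits from $p$ to $q$ with $\operatorname{ind}p=\operatorname{ind}q+1$. Their signed counts are the incidence coefficients of the Novikov complex. For a Morse map $M\to\mathbb R/\mathbb Z$, these are Laurent series $\sum_k n_k(p,q)t^k$.

Novikov's exponential growth conjecture has two published forms, both quoted in [P3].

* **Arnold's formulation [A].** Generically, the number of orbits from $p$ to $q$ of action at most $L$ grows at most exponentially in $L$.
* **Novikov's formulation [N].** For analytic forms with integral periods, the series have positive radius of convergence.

### Previous results

Arnold [A] studied the analogous problem for iterates of a diffeomorphism, where there are no zeros. Pajitnov proved that the incidence coefficients are rational functions for a $C^0$-open and $C^0$-dense set of transverse gradients [P1, P2]. He obtained the unsigned exponential bound for a $C^0$-dense set [P2, Theorems D and E]. He also showed that the radius of convergence can be arbitrarily small [P4].

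Burghelea and Haller proved that the unstable manifolds have exponential volume growth for a $C^0$-dense set of fields with a Lyapunov form. They conjectured $C^1$-density [BH, Conjecture 1].

These results use perturbations that are small only in $C^0$. I know of no earlier general result in the $C^1$ topology or for almost every gradient, and of no counterexample in the analytic case.

### New results

Say that $(X,\omega)$ has **exponential growth** if there is a constant $C$ such that, for all $L\ge0$, each of the following is at most $e^{C(L+1)}$:

* **(E1)** the $(n+1)$-volume, counted with multiplicity, of the graph
$$\{(x,\varphi_tx): t\ge0,\ \text{the segment }\varphi_{[0,t]}x\text{ has action}\le L\};$$
* **(E2)** for each zero $p$, the volume of the part of $W^u(p)$ reached from $p$ with action at most $L$;
* **(E3)** whenever $\operatorname{ind}p=\operatorname{ind}q+1$, the number of orbits from $p$ to $q$ of action at most $L$.

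When $M$ is real analytic, we embed it analytically in the ball $\{|x|\le 1/2\}\subset\mathbb R^N$ (Morrey–Grauert). Let $E_i$ be the tangential projection of the $i$-th coordinate vector. We regard metrics as positive symmetric forms on $T^*M$.

**Theorem A.** *Let $\omega$ be an analytic closed Morse form, $G$ an analytic metric, and $\varepsilon>0$. Put*
$$G_a=G+\sum_{i\le j}\Big(\sum_{\alpha\in\mathbb N^N}a_{ij,\alpha}x^\alpha\Big)E_i\cdot E_j,$$
*where the dot is the symmetric product and the $a_{ij,\alpha}$ are independent and uniform in $[-\varepsilon,\varepsilon]$. For almost every $a$ for which $G_a$ is positive, the gradient $-G_a\omega$ is transverse, has nondegenerate closed orbits, and has exponential growth.*

**Theorem B.** *Let $X$ be a smooth field with hyperbolic zeros and a Lyapunov form $\omega$. Suppose that $X$ is analytic, for example linear, in some chart at each zero. Then $X$ is a $C^\infty$-limit of fields that equal $X$ near the zeros, have Lyapunov form $\omega$, are transverse, have nondegenerate closed orbits, and have exponential growth.*

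*In particular, the Burghelea–Haller conjecture holds, even in the $C^\infty$ topology. Also, for every smooth Morse form, the metrics whose gradients are transverse with exponential growth are $C^\infty$-dense.*

**Theorem C.** *Let $(A_k)$ be any sequence of positive numbers. There are a closed analytic 6-manifold, an analytic circle-valued Morse function, an analytic metric with transverse gradient, and zeros $P,Q$ such that $|n_k(P,Q)|>A_k$ for infinitely many $k$.*

Thus Arnold's formulation is true for analytic data, with "generically" meaning "almost surely". Novikov's formulation is true for almost every analytic metric and false for some. We make no claim about Baire-generic smooth gradients.

### Method

The starting point is the idea of Harvey and Lawson [HL] of studying the graph of a flow instead of the maps $\varphi_t$. We use two of their observations.

1. Near a zero, the graph has a bounded parametrization however long the orbit lingers there [HL, Lemma 3.5].
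2. The part of the graph at infinite time lies in products of stable and unstable manifolds, which have smaller dimension.

For a non-exact form, an orbit can return to the zeros arbitrarily often, so both observations must be made quantitative. In §3 we combine the first with Yomdin's reparametrization method [Y] and a theorem of Binyamini and D. Novikov [BN]. A passage of duration $m$ then costs only a power of $m$, although the derivative of the flow is exponential in $m$.

In §4 we show that, under a Diophantine condition, these costs multiply to an exponential in the action, apart from boundedly many very long passages. The second observation controls those. In §5 we show that the Diophantine condition holds almost surely.

Throughout, $C$ and $c$ are positive constants that may change from line to line.

## 2. Mild maps

For $A\ge1$, call a smooth map $\sigma$ between subsets of Euclidean spaces **$A$-mild** if
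$$\|D^j\sigma\|\le A^j(j!)^3\qquad(j\ge1).$$
Maps that are locally mild form the Gevrey class of order 3. This class contains the analytic maps and has cutoff functions. The flow of a vector field in this class is in the class, jointly in time and space [Ko].

Two operations will be used repeatedly.

*Subdivision.* Precomposing with homotheties onto overlapping subcubes replaces an $A$-mild map on $(0,1)^d$ by at most $(2A)^d$ maps that are 1-mild and together have the same image.

*Composition.* If $\sigma$ is $A$-mild and $\psi$ is $B$-mild, then $\psi\circ\sigma$ is $A(1+B)$-mild. Indeed, $l!\prod j_i!\le j!$ for positive integers with $j_1+\dots+j_l=j$. So Faà di Bruno's formula gives
$$\frac{\|D^j(\psi\circ\sigma)\|}{j!}\le (j!)^2A^j\sum_{l=1}^j\binom{j-1}{l-1}B^l\le (j!)^2A^j(1+B)^j.$$

We use the following case of [BN, Theorem 3].

**Parametrization theorem.** *Let $Y\subset(0,1)^l$ have dimension at most $d$ and be defined by polynomial equations whose degrees sum to at most $\beta$. Then $Y$ is covered by the images of at most $C\beta^C$ maps $(0,1)^d\to Y$, each $C\beta^C$-mild. Here $C$ depends only on $l$.*

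The bound in [BN] is $\|D^\alpha\phi\|\le\alpha!(A|\alpha|^2)^{|\alpha|}$ with $A$ polynomial in $\beta$. It implies that $\phi$ is $CA$-mild in our sense.

**Lemma 1.** *Let $\sigma$ be $A$-mild and let $\beta\ge1$ be an integer. Let $\ell$ be a homothety from $(0,1)^d$ onto a cube of side $\rho\le(2A\sqrt d\,\beta^3)^{-1}$ in the domain of $\sigma$. Let $P$ be the Taylor polynomial of $\sigma$ of degree $\beta-1$ at the centre of that cube. Then*
$$\|D^j((\sigma-P)\circ\ell)\|\le2^{-\beta}(j!)^3\qquad(j\ge0).$$

*Proof.* For $j\ge\beta$, the left side is at most $(A\rho)^j(j!)^3$. For $j<\beta$, Taylor's formula bounds it by $(A\rho\sqrt d)^\beta(\beta!)^3\le2^{-\beta}$. ∎

**Lemma 2.** *Let $\Phi:(0,1)^d\to\mathbb R^l$ be $A$-mild and let $0<\delta\le1/2$. If $E$ is a union of $J$ balls of radius $r\ge\delta$, then*
$$\int_{\Phi^{-1}(E)}\operatorname{Jac}\Phi\le C|\log\delta|^CJr^d,\qquad C=C(A,d,l).$$

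*Proof.* The Jacobian is at most the sum of the absolute values of the $d\times d$ minors, so we may assume $l=d$. Apply Lemma 1 with $\beta=\lceil d\log_2(1/\delta)\rceil$ on $C\beta^{3d}$ cubes.

On each rescaled cube, the Jacobians of $\Phi$ and of its Taylor polynomial $P$ differ by at most $C\delta^d$. Moreover, $P$ maps $\Phi^{-1}(E)$ into $J$ balls of radius $2r$. By Bézout's theorem, a point has at most $\beta^d$ nondegenerate preimages under $P$. The area formula therefore bounds the contribution of each cube by $C\beta^dJr^d$. ∎

## 3. The graph of the flow near a zero

In §§3–4, $M$ is analytic. The field $X$ is Gevrey of order 3, is analytic near its hyperbolic zeros, and has a Lyapunov form. Put $f=\varphi_1$. A **patch** is a 1-mild map $(0,1)^d\to M$, where $1\le d\le n+1$.

At each zero $p$, choose analytic coordinates $z=(z^s,z^u)$ in which the local stable and unstable manifolds are the coordinate subspaces. Write $|z|=\max(|z^s|,|z^u|)$. After a linear change and a rescaling, $f$ is holomorphic on the complex ball $|z|\le7$, and there
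$$f(z)=(Az^s,Bz^u)+\Theta(z),\qquad \|A\|,\|B^{-1}\|\le\lambda<1,\qquad \|D\Theta\|\le\tfrac{1-\lambda}{3}.$$
Since the coordinate subspaces are invariant, there is $\kappa>0$ with
$$|f(z)^s|\le e^{-\kappa}|z^s|,\qquad |f(z)^u|\ge e^{\kappa}|z^u|.\tag{1}$$

Let $B_p$ be the real ball $|z|\le1$, with stable and unstable discs $D^s_p$ and $D^u_p$. We take the charts so small that $B_p\cup f(B_p)$ misses $B_q$ for $p\ne q$. Let $\Lambda\ge2$ bound $\|Df\|$ on the complex balls, and also the Lipschitz constants of $f^{\pm1}$ on $M$.

We parametrize the graph of $f^m$ by the incoming stable coordinate and the outgoing unstable coordinate. This is the parametrization of [HL], in the nonlinear form due to Shilnikov [S].

For complex $w$ with $|w|<4$, a sequence $z_0,\dots,z_m$ is an orbit with $z_0^s=w^s$ and $z_m^u=w^u$ exactly when
$$z_j^s=A^jw^s+\sum_{i<j}A^{j-1-i}\Theta(z_i)^s,\qquad z_j^u=B^{j-m}w^u-\sum_{j\le i<m}B^{j-1-i}\Theta(z_i)^u.$$
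The right sides define a contraction of ratio $1/3$ on the sequences with all $|z_j|\le6$. So there is a unique such orbit. It is holomorphic in $w$, and real for real $w$. Put $e_m(w)=z_0$.

The map $b_m(z)=(z^s,f^m(z)^u)$ is a left inverse of $e_m$. Hence $\|(De_m)^{-1}\|\le\Lambda^m$. Also
$$\Psi_m(w,v)=f^m\big(e_m(w)+\Lambda^{-m}v\big)$$
is holomorphic and bounded by 7 on $\{|w|<4,\ |v|<1\}$. By Cauchy's estimates, $e_m$ and $\Psi_m$ are $C$-mild on $\{|w|\le3,\ |v|\le1/2\}$, with $C$ **independent of $m$**.

**Proposition 3.** *Let $\sigma$ be a patch and $m\ge1$. Let $E$ be the set of $u$ such that $f^j\sigma(u)\in2B_p$ for $0\le j\le m$. Then $E$ is covered by the images of at most $Cm^C$ maps $\theta:(0,1)^d\to(0,1)^d$ such that $\theta$ is 1-mild and $f^m\sigma\theta$ is a patch. The constant $C$ is independent of $\sigma$ and $m$.*

*Proof.* After a bounded subdivision, and discarding pieces that miss $2B_p$, we may assume that $\sigma$ takes values in the chart. The map
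$$F(u,w)=\sigma(u)-e_m(w)$$
is $C$-mild for $|w|\le3$.

Let $\beta=C_*m$, where $C_*$ is a large integer. Cover $(0,1)^d\times\{|w|\le2\}$ by $C\beta^C$ cubes $Q=Q'\times Q''$ in the domain of $F$, of side $\rho\asymp\beta^{-3}$ as in Lemma 1. Arrange that each point $(u,w)$ lies in a cube for which $w$ has distance at least $\rho/4$ from $\partial Q''$.

On each cube write $F=P+R$, with $P$ the Taylor polynomial. Then $|R|\le2^{-\beta}$ and $\|DR\|\le2^{-\beta}/\rho$. By choosing $C_*$ large, we make $\Lambda^m2^{-\beta}/\rho$ as small as we wish, uniformly in $m$. In particular $D_wP$ is invertible, so $Y_Q=Q\cap\{P=0\}$ has dimension at most $d$.

We claim that the projections of the sets $Y_Q$ cover $E$. Let $u\in E$ and put $w=b_m(\sigma(u))$, so that $|w|\le2$. Choose a cube for $(u,w)$ as above. On the $\Lambda^{-m}$-ball about $\sigma(u)$, the map $b_m$ is $\Lambda^m$-Lipschitz, and $e_mb_m=\mathrm{id}$ by uniqueness. Therefore
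$$w'\mapsto b_m\big(\sigma(u)-R(u,w')\big)$$
maps the closed ball of radius $\Lambda^m2^{-\beta}$ about $w$ into itself. By Brouwer's theorem it has a fixed point $w'$, and then $P(u,w')=0$. This proves the claim.

Rescale $Q$ to the unit cube and apply the parametrization theorem to $Y_Q$. We obtain $Cm^C$ maps $(\theta,w):(0,1)^d\to Y_Q$. Along each of them, $\sigma\theta=e_m(w)+R(\theta,w)$. Hence
$$f^m\sigma\theta=\Psi_m\big(w,\Lambda^mR(\theta,w)\big).$$
By Lemma 1, on the rescaled cube $\Lambda^mR$ is 1-mild and bounded by $1/2$. So $\theta$ and $f^m\sigma\theta$ are $Cm^C$-mild. Subdivision finishes the proof. ∎

### Itineraries

Cut an orbit $z_0,\dots,z_T$ of $f$, with $T\ge1$, into *steps* as follows. A maximal block of $m+1\ge2$ consecutive points in one ball $B_p$ is a *passage at $p$* of duration $m$. Every remaining move $z_j\mapsto z_{j+1}$ is a *free step*, of duration 1. The *itinerary* $I$ records the durations $m_1,\dots,m_k$, which steps are passages, and the zeros at which they occur.

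Two passages are never adjacent. A free step has an endpoint outside $\bigcup B_p$, so its action is at least $c$. Thus an orbit of action at most $L$ satisfies
$$k\le C(L+1).\tag{2}$$

A point *shadows* $I$ if its orbit lies in $2B_p$ throughout the time interval of each passage of $I$ at $p$.

**Corollary 4.** *For a patch $\sigma$, the set of $u$ for which $\sigma(u)$ shadows $I$ is covered by the images of at most*
$$W(I)=\prod_{i=1}^k Cm_i^C$$
*maps $\theta$ such that $\theta$ is 1-mild and $f^T\sigma\theta$ is a patch.*

*Proof.* Use induction on $k$. For a free step, compose with $f$ and subdivide. For a passage, apply Proposition 3. The composite of the old and new maps $\theta$ is 2-mild, so one more bounded subdivision suffices. ∎

## 4. Diophantine flows have exponential growth

Call $X$ **Diophantine** if the following holds. For all zeros $p,q$ and all sets $K\subset W^u(p)\setminus\{p\}$ and $K'\subset W^s(q)$, compact in the manifold topologies, there is $C$ such that for $z\in K$ and $t\ge0$:

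* **(D1)** If $\operatorname{ind}p\le\operatorname{ind}q$, then $\operatorname{dist}(\varphi_tz,K')\ge e^{-C(t+1)}$.
* **(D2)** If $\operatorname{ind}p=\operatorname{ind}q+1$ and $\varphi_tz\in K'$, then at $\varphi_tz$ the projection $TW^u(p)\to TM/TW^s(q)$ has a right inverse of norm at most $e^{C(t+1)}$.

**Theorem 5.** *If $X$ is as in §3 and is Diophantine, then it has exponential growth.*

Choose a small analytic sphere $S_p\subset D^u_p$ that meets each nonconstant orbit of $W^u(p)$ once, transversally. Put $K_p=\{z\in D_p^u:|z|\ge\varrho\}$, where $0<\varrho\le1/\Lambda$ is so small that $S_p\subset K_p$.

### 4.1. Long passages are rare

**Lemma 6.** *There is $C_1\ge1$ with the following property. Suppose that an orbit has a passage at $p$ of duration $m$, and a later passage at $q$ of duration $m'$, with $\operatorname{ind}p\le\operatorname{ind}q$. Let $t$ be the total duration of the steps between them. Then*
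$$\min(m,m')\le C_1(t+1).$$
*If $z_0\in K_p$, we may include a fictitious initial passage at $p$ of infinite duration. If $z_T\in D^s_q$ and the last step is free, we may likewise include a fictitious final passage at $q$.*

*Proof.* Let $z$ be the last point of the first passage. Since $f(z)\notin B_p$, we have $|z|>1/\Lambda$. By (1), $|z^s|\le e^{-\kappa m}$. So either $m\le\kappa^{-1}\log\Lambda$, or $z$ is within $Ce^{-\kappa m}$ of $K_p$. Again by (1), $f^tz$ is within $Ce^{-\kappa m'}$ of $D^s_q$. Both distance bounds hold for fictitious passages too. Now (D1) gives
$$e^{-C(t+1)}\le C\Lambda^te^{-\kappa m}+Ce^{-\kappa m'}.\qquad∎$$

List the durations in the itinerary of an orbit in decreasing order, $\mu_1\ge\dots\ge\mu_k$. Put $\mu_j=1$ for $j>k$, and let $\nu=4(n+1)$.

**Lemma 7.** *For $\nu\le j\le k$, we have $\log\mu_j\le C(1+\log(k/j))^2$. Consequently*
$$\mu_\nu\le C^k,\qquad \prod_im_i\le C^k\mu_1^{\nu}.\tag{3}$$

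*Proof.* We first show that
$$\mu_j\le 2C_1\nu\,\frac kj\,\mu_{j+\lceil j/\nu\rceil}.\tag{4}$$
This is clear if $\mu_j=1$. Otherwise the $j$ longest steps are passages. List them in time order. Call the gap between two consecutive ones *bad* if the index does not decrease across it.

A strictly decreasing run of indices has length at most $n+1$. So there are at least $j/(n+1)-1\ge2j/\nu$ bad gaps. At most $j/\nu$ gaps contain more than $\nu k/j$ steps. Hence at least $\lceil j/\nu\rceil$ bad gaps contain at most $\nu k/j$ steps.

Each such gap has total duration $t\ge1$, and Lemma 6 gives $\mu_j\le2C_1t$. It therefore contains a step of duration at least $\mu_jj/(2C_1\nu k)$. These steps are distinct and are not among the $j$ longest. This proves (4).

Iterate (4) until the subscript exceeds $k$. This takes at most $C(1+\log(k/j))$ iterations, and each factor is at most $Ck/j$. The first assertion follows. Summing it over $j$ and using $\int_0^1(1+\log(1/x))^2dx<\infty$ gives (3). ∎

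Fix a large constant $\Gamma\ge2C_1$. Call the itinerary *balanced* if $\mu_j\le\Gamma k\mu_{j+1}$ for all $j<\nu$. In that case (3) gives
$$\prod m_i\le C^k,\qquad T\le C^k.\tag{5}$$

Otherwise, take the least $j<\nu$ with $\mu_j>\Gamma k\mu_{j+1}$. Put $\mu=\mu_j$ and call the $j$ longest passages *dominant*. Let $t_0$ be the total duration of all other steps. Since $\mu_1\le(\Gamma k)^\nu\mu$, we have
$$\prod m_i\le C^k\mu^\nu,\qquad t_0\le k\mu_{j+1}<\mu/\Gamma.\tag{6}$$
In particular $C_1(t_0+1)<\mu$. By Lemma 6, **the indices strictly decrease along the dominant passages, including any fictitious ones.**

We shall prove that each itinerary with $k$ steps contributes at most
$$C^k\prod m_i^{-2}\tag{7}$$
to each of (E1)–(E3). The sum of $\prod m_i^{-2}$ over all itineraries with $k$ steps is at most $C^k$. So (2) and (7) imply Theorem 5.

### 4.2. The volume bounds

For (E1), let $d=n+1$. Write $t=s+T$, with $s\in[0,1]$ and $T$ an integer, and use the itinerary of $z_0=\varphi_sx$. The part with $T=0$ has finite volume. Cover $M\times[0,1]$ by finitely many charts $u\mapsto(x(u),s(u))$ such that $x(u)$ and $\sigma(u)=\varphi_{s(u)}x(u)$ are patches. By Corollary 4, the part of the graph with itinerary $I$ is covered, with multiplicity, by $CW(I)$ maps
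$$\Phi=(x\theta,\ f^T\sigma\theta),$$
each $C$-mild.

For (E2), let $d=\operatorname{ind}p$, which we may assume positive. We have $W^u(p)=D^u_p\cup\bigcup_{T\ge1}f^T(K_p)$. Cover $K_p$ by finitely many patches $\sigma$ in $W^u(p)$, and use the maps $\Phi=f^T\sigma\theta$.

In both cases a balanced itinerary contributes at most $CW(I)$. By (5), this gives (7).

Suppose that $I$ is not balanced, and put $\delta=e^{-\kappa\mu}$. Let the first dominant passage be at $q'$ and the last at $q$. By (1), the first starts within $C\delta$ of $D^s_{q'}$, and the last ends within $C\delta$ of $D^u_q$. The parts of the orbit before and after them last at most $t_0$.

In case (E1), the set $\varphi_{[-1,0]}(D^s_{q'})\times D^u_q$ is a compact piece of a manifold of dimension
$$n-\operatorname{ind}q'+\operatorname{ind}q\le n=d-1.$$
In case (E2), the fictitious initial passage gives $\dim D^u_q\le\operatorname{ind}p-1=d-1$.

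So in both cases the points with itinerary $I$ lie in $C\delta^{1-d}$ balls of radius $C\Lambda^{t_0}\delta$. By Lemma 2, their volume is at most
$$CW(I)\,\mu^C\Lambda^{dt_0}\delta\le C^k\mu^Ce^{-\kappa\mu/2}.$$
Here we used (6) and took $\Gamma$ large. After multiplication by $\prod m_i^2\le C^k\mu^{2\nu}$, this is still at most $C^k$, uniformly in $\mu$. This proves (7).

### 4.3. Counting orbits

Let $\operatorname{ind}p=d+1$ and $\operatorname{ind}q=d$. If $d=0$ there are at most two orbits, so assume $d\ge1$.

For an orbit $\gamma$ from $p$ to $q$, let $z_\gamma$ be its point on $S_p$. Let $T$ be the first integer with $f^Tz_\gamma\in D^s_q$. By (1), the last step of the resulting itinerary $I$ is free. We may therefore add fictitious passages at both ends. No integer lies strictly between $d+1$ and $d$, so $I$ is balanced.

Consider $g=(f^T)^u:S_p\to\mathbb R^d$ near $z_\gamma$, in the coordinates at $q$. It vanishes at $z_\gamma$. It is defined on a ball of radius $e^{-CT}$ and has $C^2$-norm at most $e^{CT}$ there. Since $TW^u(p)=TS_p\oplus\mathbb RX$ and $X$ is tangent to $W^s(q)$, condition (D2) gives
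$$\|Dg(z_\gamma)^{-1}\|\le e^{CT}.$$

Take $\delta=e^{-C'T}$ with $C'$ large. By the inverse function theorem, the points $z_\gamma$ with itinerary $I$ have disjoint neighbourhoods $U_\gamma\subset S_p$, each mapped by $g$ diffeomorphically onto the $\delta$-ball about $0$. Their diameters are at most $e^{CT}\delta$. So all their points shadow $I$ and are sent into $2B_q$ by $f^T$.

Apply Corollary 4 to finitely many patches $\sigma$ covering $S_p$. After a bounded subdivision, the patches $f^T\sigma\theta$ that meet $2B_q$ lie in the chart at $q$. Apply Lemma 2 to their $u$-components, with $E$ the $\delta$-ball. If $N_I$ is the number of orbits with itinerary $I$, the area formula gives
$$N_I\,\delta^d\le CW(I)\,T^C\delta^d.$$
By (5), this implies (7). Theorem 5 is proved. ∎

## 5. Almost every flow is Diophantine

Let $X,Z_1,\dots,Z_J$ be smooth fields on the analytic manifold $M$, and put
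$$X_a=X+\sum_{j,\alpha}a_{j,\alpha}x^\alpha Z_j,\qquad a_{j,\alpha}\in[-\varepsilon,\varepsilon].$$
Give the parameter cube its product topology and product probability measure. Since $|x|\le1/2$ on $M$, the map $a\mapsto X_a$ is continuous into $C^\infty$.

**Proposition 8.** *Let $\Omega$ be an open set of parameters, $\mathcal Z\subset M$ a finite set, and $O\subset M\setminus\mathcal Z$ an open set. Assume that:*

1. *the $Z_j$ vanish on $\mathcal Z$, and for $a\in\Omega$ the field $X_a$ has zero set $\mathcal Z$ and hyperbolic zeros;*
2. *on $O$, the fields $X$ and $Z_j$ are analytic and the $Z_j$ span $TM$;*
3. *for $a\in\Omega$, every nonconstant orbit of $X_a$ meets $O$.*

*Then for almost every $a\in\Omega$, the field $X_a$ is Diophantine and transverse, and its closed orbits are nondegenerate.*

*Proof.* By second countability, it suffices to work in a small neighbourhood $\Omega_0$ of a given $a_0\in\Omega$. Fix zeros $p,q$, and put $d=\operatorname{ind}p-1$ and $l=\operatorname{ind}q$. The conditions on this pair are trivial unless $d\ge0$ and $l\ge1$, which we assume.

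The nonconstant orbits in $W^u(p)$ are parametrized by a sphere. So there is a compact set $O'\subset O$ whose interior meets all of them when $a=a_0$. Choose a small neighbourhood $V$ of $\mathcal Z$ whose closure misses $O'$.

The stable manifold theorem with parameters gives two maps for $a\in\Omega_0$:

* an embedding $\iota_a:S^d\to W^u_{\rm loc}(p)\subset V$, meeting each nonconstant orbit of $W^u(p)$ once, transversally;
* a submersion $H_a$, from a fixed neighbourhood of $q$ to $\mathbb R^l$, with zero set $W^s_{\rm loc}(q)$.

These maps are uniformly $C^2$, with $a$ measured in the $\ell^\infty$ norm. Their first variations under a variation $Y$ of the field are bounded by $C\sup_V|Y|$. This follows from the usual construction by bounded half-orbits in $V$: the variation is a bounded solution of the linearized equation with forcing term $Y$.

For integers $T$, define
$$F_T(z,a)=H_a\big(\varphi^a_T\iota_a(z)\big).$$
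We consider points $(z,a)$ whose endpoint $\varphi_T^a\iota_a(z)$ lies in a fixed smaller compact neighbourhood of $q$. On a ball of radius $e^{-CT}$ about such a point, $F_T$ is defined and has $C^2$-norm at most $e^{CT}$.

**Step 1. For large $T$, at every such point and for every unit vector $\xi\in\mathbb R^l$, some $(j,\alpha)$ satisfies**
$$|\alpha|\le CT,\qquad |\xi\cdot\partial F_T/\partial a_{j,\alpha}|\ge e^{-CT}.\tag{8}$$

We use an interpolation polynomial, in the spirit of Kaloshin and Hunt [KH]. The point is that along an unstable orbit, the product of the return distances is only exponentially small.

Let $\gamma(t)=\varphi_t^a\iota_a(z)$. Choose a point $x_0=\gamma(t_0)$ with $0<t_0\le C$, an analytic transversal disc $\Sigma$ through $x_0$, and a short flow box $U=\varphi^a_{[-\tau,\tau]}\Sigma\subset O'$. The backward orbit converges to $p$, so we can arrange that $\gamma((-\infty,t_0-\tau])$ stays at distance at least $c$ from $\Sigma$. By compactness of $S^d$, these choices can be made with uniform constants after shrinking $\Omega_0$.

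Let $y$ be analytic coordinates on $\Sigma$ centred at $x_0$, extended to $U$ so as to be constant along orbits. Let $t_0<t_1<\dots<t_b\le T+\tau$ be the times at which $\gamma$ meets $\Sigma$. Then $b\le CT$. Put $y_i=y(\gamma(t_i))$.

Flow backwards for time $t_i-t_{i-1}$. This takes $\gamma(t_i)$ to a point of $\Sigma$, and it takes $x_0$ to a point at distance at least $c$ from $\Sigma$. Hence
$$|y_i|\ge c\,e^{-C(t_i-t_{i-1})}\qquad(1\le i\le b).$$

Using an analytic retraction onto $M$, extend $y$ holomorphically to a ball of fixed radius $2r$ about $x_0$ in $\mathbb C^N$. Take $r$ so small that this ball meets $M$ inside $U$. On the ball, the function
$$v(x)=\prod_{i=1}^b\Big(1-\frac{y(x)\cdot y_i}{|y_i|^2}\Big)$$
is holomorphic and bounded by $e^{CT}$. It equals 1 on the first arc of $\gamma|_{[0,T]}$ in $U$ and vanishes on all later arcs.

Let $v_\beta$ be its Taylor polynomial of degree $\beta$ at $x_0$. Then $|v-v_\beta|\le e^{CT}2^{-\beta}$ for $|x-x_0|\le r$, and $|v_\beta|\le e^{CT}C^\beta$ on $M$. Put
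$$u(x)=v_\beta(x)\,(1-|x-x_0|^2)^{\beta'}.$$

Let $\xi(t)=\xi\circ DH_a\circ D\varphi^a_{T-t}$, a covector at $\gamma(t)$. It satisfies $e^{-C_2T}\le|\xi(t)|\le e^{C_2T}$ for some constant $C_2$. By assumption 2, one of the fields $Z=\pm Z_j$ satisfies
$$\langle\xi(t),Z\rangle\ge c|\xi(t_0)|\qquad(|t-t_0|\le\tau),$$
provided $\tau$ was chosen small.

The variation of $\xi\cdot F_T$ in the direction $uZ$ is
$$\int_0^T u(\gamma(t))\,\langle\xi(t),Z\rangle\,dt+O\big(e^{CT}\sup_V|u|\big).$$
Replace $v_\beta$ by $v$ inside the $r$-ball about $x_0$, and by $0$ outside it. Then only the first arc contributes, and it contributes at least $ce^{-C_2T}/\sqrt{\beta'}$. The total error is at most
$$e^{CT}\big(2^{-\beta}+C^\beta e^{-r^2\beta'}\big),$$
with $C$ independent of $\beta$ and $\beta'$.

Take $\beta$ to be a large multiple of $T$, and then $\beta'$ a larger multiple of $T$. For large $T$ the variation is at least $e^{-CT}$. The polynomial $u$ has degree at most $CT$, and the absolute values of its coefficients sum to at most $e^{CT}$. So one of its monomials satisfies (8).

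**Step 2. The Diophantine condition.**

There are at most $CT^C$ parameters with $|\alpha|\le CT$. By (8) and the Cauchy–Binet formula, at each point under consideration some $l$ of these parameters, denoted $a'\in\mathbb R^l$, satisfy
$$|\det D_{a'}F_T|\ge e^{-CT}.\tag{9}$$

Let $0<\eta<1$. Call $(z,a)$ *bad* in the following cases:

* $d<l$ and $|F_T(z,a)|\le\eta$;
* $d=l$, $F_T(z,a)=0$ and $|\det D_zF_T(z,a)|\le\eta$.

We claim that the parameters $a$ admitting a bad point have measure at most $e^{CT}\eta$.

Fix a choice of the $l$ coordinates $a'$, and freeze all other coordinates. About each bad point satisfying (9) there is a ball of radius $e^{-CT}$ on which
$$(z,a')\mapsto(z,F_T)$$
is a diffeomorphism with bi-Lipschitz constant $e^{CT}$. At most $e^{CT}$ such balls cover these bad points.

If $d<l$, the bad points in one ball lie in $C\eta^{-d}$ sets of diameter $e^{CT}\eta$. Their projection to the $a'$-space has measure at most $e^{CT}\eta^{l-d}$.

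If $d=l$, the zero set in one ball is a graph $a'=h(z)$, with $Dh=-(D_{a'}F_T)^{-1}D_zF_T$. At bad points $|\det Dh|\le e^{CT}\eta$. By the area formula, their projection has measure at most $e^{CT}\eta$.

Sum over the balls, apply Fubini's theorem, and sum over the choices of coordinates. This proves the claim.

Now take $\eta=e^{-C_*T}$ with $C_*$ large. By the Borel–Cantelli lemma, almost every $a$ has no bad points for all sufficiently large $T$.

This gives (D1) and (D2). Indeed, each point of $K$ differs from a point of $\iota_a(S^d)$ by a bounded flow time. Also, flowing for any sufficiently long time carries $K'$ into $W^s_{\rm loc}(q)$, close to $q$. So an orbit segment in (D1) or (D2) can be changed at both ends, by times bounded in terms of $a,K,K'$, into one of the segments just considered with $T$ large. This changes distances and angles by bounded factors.

**Step 3. Transversality and closed orbits.**

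For every $d$ and all large $T$, (8) shows that $F_T$ is a submersion in the finitely many parameters with $|\alpha|\le CT$. By the theorems of Sard and Fubini, for almost every $a$, zero is a regular value of all these maps $F_T(\cdot,a)$. This is transversality.

Finally, consider a simple closed orbit of some $X_{a_1}$. Take a section at a point $x_1\in O$ of the orbit, with return map $P_a$. Smooth variations of the field supported in a flow box at $x_1$ realize every variation of the 1-jet of $P_{a_1}$ at $x_1$. Such variations have the form $\sum u_jZ_j$, and polynomials are $C^\infty$-dense. Hence
$$(x,a)\mapsto(P_a(x)-x,\ DP_a(x))$$
is a submersion in finitely many parameters near $(x_1,a_1)$.

The pairs $(0,A)$ for which $A$ has a root of unity as an eigenvalue form a countable union of submanifolds of codimension greater than $n-1$. The section has dimension $n-1$. By Sard and Fubini, for almost every $a$ near $a_1$ these submanifolds are avoided near $x_1$. Countably many such neighbourhoods cover all triples consisting of a parameter, a periodic point and its least period. ∎

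## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Apply Proposition 8 with $X=-G\omega$ and $Z_{ij}=-(E_i\cdot E_j)\omega$. Let $O$ be the complement of the zeros of $\omega$, and let $\Omega$ be the set where $G_a$ is positive. The tensors $E_i\cdot E_j$ span the symmetric tensors at every point, so the $Z_{ij}$ span $TM$ on $O$. Every $X_a$ is analytic, so Theorem 5 applies. ∎

**Proof of Theorem B.** Choose an analytic structure on $M$ in which $X$ is analytic near its zeros. To do so, start with any analytic structure. At each zero, take an analytic chart with the same 1-jet as the given chart. The transition germs are tangent to the identity, so they extend to a diffeomorphism of $M$. Transport the structure by it.

Take a small neighbourhood $V_0$ of the zeros such that $X$ is analytic near $\overline V_0$. By hyperbolicity, we may assume that $\overline V_0$ contains no nonconstant full orbit of any field $C^1$-close to $X$. Let $\chi$ be a Gevrey cutoff equal to 0 near the zeros and to 1 outside $V_0$. Let $X^{\rm an}$ be an analytic field that is $C^\infty$-close to $X$.

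Apply Proposition 8 to the field $(1-\chi)X+\chi X^{\rm an}$, with $Z_j=\chi E_j$, $O=M\setminus\overline V_0$ and $\varepsilon$ small. All the resulting fields are Gevrey, are close to $X$, and equal $X$ near the zeros. They have Lyapunov form $\omega$, because $\omega(X)\le-c$ on the support of $\chi$. Theorem 5 gives the first assertion.

The growth condition in [BH] asks that the intrinsic ball of radius $r$ about $p$ in $W^u(p)$ have volume at most $e^{Cr}$. The action is a primitive of $-\omega$ on $W^u(p)$, so it is at most $Cr$ on this ball. Thus (E2) gives the condition for $r$ bounded away from zero, and for small $r$ it is trivial. The zeros in [BH] are linear by convention, so their conjecture follows.

Finally, let $\omega$ be a smooth Morse form. Any metric can be $C^\infty$-approximated by one that is analytic in Morse charts near the zeros. Apply the first assertion to its gradient. A small change of the gradient supported where $\omega\ne0$ is induced by a small change of the metric. ∎

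## 7. An analytic counterexample

We insert a resonant skew product between two gradient flows. The use of resonant skew products to produce fast growth of intersections goes back to Kozlovski [Kz].

### 7.1. The vector field

On the round sphere $S^2\subset\mathbb R^3$, let $h=x_1^2-x_3^2+x_2/10$. It has two maxima, two minima, and two saddles $(0,\pm1,0)$ with values $\pm1/10$. The stable separatrices lie in the invariant circle $x_3=0$ and come from the maxima. The unstable separatrices lie in $x_1=0$ and go to the minima. So $-\nabla h$ is transverse.

Cut the sphere along regular levels into
$$S_+=\{h\ge0\},\qquad S_0=\{-1/5\le h\le0\},\qquad S_-=\{h\le-1/5\}.$$

Give $\mathbb T^4$ coordinates $\theta_1,\theta_2\in\mathbb R/\mathbb Z$ and $w=w_1+iw_2\in\mathbb C/\mathbb Z[i]$. Put
$$h_+=-\cos2\pi\theta_1-\cos2\pi\theta_2-\cos4\pi w_1-\cos2\pi w_2,$$
$$h_-=\cos2\pi\theta_1+\cos2\pi\theta_2+\cos2\pi w_1+\cos2\pi w_2.$$

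Let $\mathcal A$ be the Banach space of functions $g:\mathbb T^2\to\mathbb C$ with $\sum_{\mathbf n}|\hat g(\mathbf n)|e^{|\mathbf n|}<\infty$. For $(a,b,g)$ in the Baire space $\mathcal P=(1,2)\times\mathbb R\times\mathcal A$, let $V$ be the analytic field on $\mathbb T^4$ given by
$$\dot\theta_1=a,\qquad\dot\theta_2=ab,\qquad\dot w=a\,g(\theta_1,\theta_2).$$
Denote its flow by $\psi_t$.

Take the field $(-\nabla h,-\nabla h_\pm)$ on $S_\pm\times\mathbb T^4$, and the field $(-\nabla h,V)$ on $S_0\times\mathbb T^4$. These fields are analytic and transverse to the boundaries. Glue the three pieces by the identity on the boundaries, using flow time as the collar coordinate. The result is a closed analytic manifold $M$, homeomorphic to $S^2\times\mathbb T^4$. It carries an analytic field $X$ and an analytic projection to $S^2$.

**The field $X$ is transverse for a residual set of parameters.** Over $S_+$ and over $S_-$, it is a product of transverse gradients. It remains to consider a zero $(p,x)$ over $S_+$ and a zero $(q,y)$ over $S_-$.

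Let $s$ range over the manifold of base orbits from $p$ to $q$. Let $\tau(s)>0$ be the time that $s$ spends in $S_0$. Transversality means that the map
$$(s,z)\mapsto\psi_{\tau(s)}(z),\qquad z\in W^u(x),\tag{10}$$
is transverse to $W^s(y)$.

The derivative of (10) with respect to $a$, $b$ and the constant term of $g$ is triangular and onto. By Sard's theorem, transversality holds for a dense set of parameters. It is an open condition on compact pieces of the source and of $W^s(y)$. Countably many such pieces suffice, which proves the assertion.

### 7.2. The incidence coefficient

The lune $\{x_1>0,\ x_3>0\}$ consists of all base orbits from one maximum $p$ to one minimum $q$. These orbits form an open interval. At one end they approach the lower saddle, and $\tau(s)\to\infty$. At the other end they approach the upper saddle, and $\tau(s)$ tends to a finite limit $\tau_*$.

In the coordinates $(\theta_1,\theta_2,w_1,w_2)$, take $x=(0,\frac12,\frac14,0)$ and $y=(0,\frac12,0,0)$. For $h_+$ and $h_-$ respectively,
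$$W^u(x)=\{0\}\times(0,1)\times(0,\tfrac12)\times\{0\},\qquad W^s(y)=\{0\}\times(0,1)\times\{0\}\times\{0\}.$$
The zeros $P=(p,x)$ and $Q=(q,y)$ have indices 4 and 3. Let $n_k(P,Q)$ be the signed count of orbits from $P$ to $Q$ along which $\theta_1$ increases by $k$. Define the closed curve
$$\Sigma_k(\theta)=\int_0^kg(t,\theta+bt)\,dt,\qquad\theta\in\mathbb R/\mathbb Z.$$

Suppose that $X$ is transverse, that $k>2\tau_*$, and that for some $\zeta\in\mathbb Z[i]$,
$$0<|\Sigma_k(\theta)-\zeta|<\tfrac12\quad\text{for all }\theta.\tag{11}$$
We claim that
$$n_k(P,Q)=\pm\operatorname{wind}(\Sigma_k,\zeta).\tag{12}$$

The orbits being counted are the solutions $(s,\theta,r)$ of
$$a\tau(s)=k,\qquad r+\Sigma_k(\theta)=\zeta,\qquad 0<r<\tfrac12.$$
The excluded values $\theta=0$ and $\theta+kb=0$ do not occur among the solutions. They would give orbits between zeros of nondecreasing index, contrary to transversality.

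The Jacobian of the $(\theta_1,w)$-components of (10) is block triangular. So, up to one overall sign, a solution has sign
$$\operatorname{sign}\tau'(s)\cdot\operatorname{sign}\operatorname{Im}\Sigma_k'(\theta).$$
The first factors sum to $\pm1$, since $k/a>\tau_*$. The second factors count the signed crossings of $\Sigma_k-\zeta$ with the negative real axis. This proves (12).

Let $\mathcal U_J\subset\mathcal P$ be the set of parameters for which some $k>\max(J,2\tau_*)$ satisfies (11) with winding number greater than $A_k$. This set is open. We show that it is dense.

Approximate $g$ by a trigonometric polynomial with mean in $\mathbb Q[i]$. Approximate $b$ by a reduced fraction $j/l$ with $l$ larger than the degree of that polynomial. Let $k$ be a large multiple of $l$ such that $\zeta=k\hat g(0)\in\mathbb Z[i]$.

Each nonconstant mode $(n_1,n_2)$ of $g$ has frequency $n_1+n_2j/l$ along the orbit. This frequency is nonzero and lies in $\frac1k\mathbb Z$. Therefore $\Sigma_k\equiv\zeta$.

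Choose an integer $m>A_k$, and add $\delta e^{2\pi im(l\theta_2-j\theta_1)}$ to $g$, with $\delta>0$ arbitrarily small. Then
$$\Sigma_k(\theta)=\zeta+k\delta e^{2\pi iml\theta}.$$
This curve satisfies (11) and has winding number $ml>A_k$. So $\mathcal U_J$ is dense.

By Baire's theorem, some parameter lies in every $\mathcal U_J$ and makes $X$ transverse. Fix it. By (12), $|n_k(P,Q)|>A_k$ for infinitely many $k$.

### 7.3. The field is an analytic gradient

**A smooth Lyapunov form.** Let $\chi_\pm:S^2\to[0,1]$ be supported in the interior of $S_\pm$ and equal to 1 near the critical points there. For small $\delta>0$, put
$$H=h+\delta(\chi_+h_++\chi_-h_-).$$
Then $X(H)<0$, except at the zeros of $X$ and on the fibre $F$ over the lower saddle, where $X(H)=0$.

Choose a smooth closed form $\eta$ representing the class of the continuous map $\theta_1:M\to\mathbb R/\mathbb Z$. We may take $\eta=d\theta_1$ near $F$ and $\eta=0$ near the zeros. Then $\eta(X)=a>0$ near $F$. For large $\lambda$, the form $\omega_0=\lambda\,dH-\eta$ is therefore a Morse Lyapunov form with integral periods. Near each zero, $X=-\operatorname{grad}\omega_0$ for a product metric.

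**An analytic form.** Write $\omega_0$ as an analytic harmonic form plus $du$. Approximate $u$ in $C^2$ by an analytic function with the same 2-jets at the zeros. This gives an analytic closed form $\omega$ cohomologous to $\omega_0$.

Let $\rho$ be the distance to the zeros. Then $\omega_0(X)\le-c\rho^2$, while $|(\omega-\omega_0)(X)|$ is at most an arbitrarily small multiple of $\rho^2$. So $\omega$ is a Morse Lyapunov form with the same zeros. It is the differential of an analytic map $M\to\mathbb R/\mathbb Z$.

**An analytic metric.** Choose an analytic metric $G_0$ that agrees with the product metrics at the zeros. Then $R=-X-G_0\omega$ vanishes to second order there.

The components of $\omega$ generate the maximal ideal at each zero. So, locally everywhere on $M$, we can write $R=B(\cdot,\omega,\omega)$ for an analytic 3-tensor $B$ symmetric in its last two arguments. By Cartan's Theorem B for real analytic manifolds, a surjection of coherent sheaves is onto on global sections. Hence $B$ can be chosen globally. Put
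$$G_1(\xi,\xi')=G_0(\xi,\xi')+B(\xi,\xi',\omega)+B(\xi',\xi,\omega)-B(\omega,\xi,\xi').$$
This tensor is symmetric and satisfies $G_1\omega=-X$. It is positive at the zeros, and elsewhere $G_1(\omega,\omega)=-\omega(X)>0$.

The analytic tensor $\Pi=G_0(\omega,\omega)G_0-G_0\omega\otimes G_0\omega$ is nonnegative and annihilates $\omega$. Away from the zeros, its null space is exactly $\mathbb R\omega$. Thus, on the compact unit cotangent bundle, $G_1$ is positive wherever $\Pi$ vanishes. For large $\lambda'$, the tensor $G=G_1+\lambda'\Pi$ is therefore an analytic metric, and $X=-G\omega$.

An orbit counted by $n_k(P,Q)$ has action $k$ plus a fixed constant. So, for suitable lifts of $P$ and $Q$, these numbers are the coefficients of the Novikov incidence series. This proves Theorem C. Taking $A_k=k!$ gives a series with radius of convergence zero. ∎
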